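\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,microtype}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\WW}{\mathcal{W}}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Concordance orders of alternating knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study linear relations among alternating knots in the smooth concordance group. An alternating knot with square-free determinant has infinite order unless it is a mutant of its mirror image. Up to mutation, we find all relations among such knots, and we split them off as a direct summand. An arbitrary alternating knot $K$ has infinite order as soon as the lattice embedding obstruction shows that $K\#K$ is not slice.
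\end{abstract}
\maketitle

\section{Introduction}

Connected sum turns the set of oriented knots in $S^3$, taken up to smooth concordance, into an abelian group~$\CC$. Its zero element is the class of the \emph{slice} knots, and the inverse of $K$ is the reversed mirror image~$-K$. If $K$ is isotopic to $-K$, that is, \emph{negative amphichiral}, then $K\#K$ is slice. Gordon asked whether all elements of order two arise in this way~\cite{Hau78}, and no torsion of any other order is known; see~\cite[Problem~1.38]{K3}. To prove that a knot has infinite order, one has to obstruct all of its multiples at once. This can be hard even when the knot is known not to be slice. For the Conway knot, which is not slice by~\cite{Pic20}, it was achieved only recently, by Donatone--Kegel--Lewark--Tru\"ol~\cite{DKLT} and by Golla--Pinz\'on-Caicedo~\cite{GP26}. The former authors also ask whether that knot generates a direct summand of~$\CC$.

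We answer both questions, on order and on summands, for a large class of alternating knots. Two knots are called \emph{mutants} if, as unoriented knots, they are related by a finite, possibly empty, sequence of Conway mutations.

\begin{theorem}\label{thm:order}
Let $K$ be an alternating knot with square-free determinant that is not a mutant of its mirror image. Then $K$ has infinite concordance order. If $K$ is prime, it generates a $\Z$-summand of~$\CC$.
\end{theorem}

The hypothesis on the mirror image holds, for example, whenever the crossing number of $K$ is odd. Some hypothesis on the determinant is needed, since there are chiral alternating knots that are slice.

Relations among two-bridge knots were classified by Lisca~\cite{Lis07}; see also Aceto--Celoria--Park~\cite{ACP20}. Livingston--Naik~\cite{LN99} proved infinite order when the determinant is divisible exactly once by a prime $p\equiv 3 \pmod 4$. Further criteria were developed, and applied to the knot tables, in~\cite{Tam02,JN07,GRS08,Col11}. The closest precursor of our work is Greene's theorem that the correction terms of the double branched cover determine an alternating knot up to mutation~\cite{Gre13}. In the situation of Theorem~\ref{thm:order}, it readily implies that $K\#K$ is not slice. Our task is to control sums with arbitrarily many terms, in which a slice disk could a priori mix all the summands.

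Write $\Sigma(K)$ for the double cover of $S^3$ branched along~$K$. The group $G=H^2(\Sigma(K);\Z)$ has odd order $\det K$ and carries the linking form. Indexing spin$^c$ structures by their first Chern classes, we regard the Ozsv\'ath--Szab\'o correction terms~\cite{OS03} as a function $d\colon G\to\Q$.

\begin{definition}\label{def:minimal}
A knot $K$ is \emph{minimal} if $G$ has no non-zero subgroup $H\subset H^\perp$ such that $d$ is constant on every coset of $H$ in~$H^\perp$.
\end{definition}

Since $|H|^2$ divides $|G|$, every knot with square-free determinant is minimal. So is every special alternating knot (Proposition~\ref{prop:special}). We will see that a minimal alternating knot has the least crossing number among all alternating knots concordant to it.

\begin{theorem}\label{thm:relations}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $K_1,\dots,K_n$ be prime minimal alternating knots, not necessarily distinct. Then $\Sigma(K_1\#\cdots\#K_n)$ bounds a smooth rational homology ball if and only if the indices can be split into pairs $\{i,j\}$ such that $K_j$ is a mutant of~$-K_i$. In particular, such a pairing exists if $K_1\#\cdots\#K_n$ is slice.
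\item Let $\mathcal K_\infty$ be a set of prime minimal alternating knots that are not mutants of their mirror images, and $\mathcal K_2$ a set of negative amphichiral prime minimal alternating knots. Suppose that no member of $\mathcal K_\infty\cup\mathcal K_2$ is a mutant of another member or of its mirror image. Then these knots form a basis of a direct summand
\[
\bigoplus_{\mathcal K_\infty}\Z\;\oplus\;\bigoplus_{\mathcal K_2}\Z/2\;\subset\;\CC .
\]
\end{enumerate}
\end{theorem}

When mutation and string orientation play no role, this answers the questions about torsion completely. Call an alternating knot \emph{rigid} if it is reversible and isotopic to each of its alternating mutants. Two-bridge knots are rigid, and so are reversible alternating knots with a simple $3$-connected Tait graph.

\begin{corollary}\label{cor:gordon}
The rigid prime minimal alternating knots generate a direct summand of $\CC$ isomorphic to $\Z^\infty\oplus(\Z/2)^\infty$. Each torsion element of this summand is represented by a negative amphichiral knot.
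\end{corollary}

For alternating knots that are not minimal, we show that a single finite test, applied to $K\#K$, takes care of all multiples of~$K$. Following Greene--Owens~\cite{GO22}, a finite-index sublattice of $\Z^m$ is \emph{cubiquitous} if each of its cosets meets $\{0,1\}^m$. By Donaldson's theorem and its refinement by correction terms, the Goeritz lattices of an alternating slice knot admit cubiquitous embeddings.

\begin{theorem}\label{thm:all}
Let $K$ be any alternating knot, and let $\Lambda$ be a Goeritz lattice, of rank~$r$, of a reduced alternating diagram of~$K$. If $\Lambda\oplus\Lambda$ has no cubiquitous embedding in $\Z^{2r}$, then some homomorphism $\CC\to\Z$ does not vanish on~$K$. In particular, $K$ has infinite concordance order.
\end{theorem}

The proofs have two ingredients. The first is a counting argument with Fourier coefficients, which shows that correction terms can only cancel in pairs. The second is a characterisation of regular (that is, totally unimodular) lattices. It lets us attach to every alternating knot a regular matroid, its \emph{core}, which is a concordance invariant. For a minimal alternating knot, the core is the cycle matroid of a Tait graph. In general, the embedding in Theorem~\ref{thm:all} exists exactly when the core is self-dual.

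We do not determine the order of every alternating knot. Double branched covers cannot see mutation, and the following case already escapes our method.

\begin{question}\label{q:mutant}
Can an alternating knot with square-free determinant have finite concordance order without being negative amphichiral?
\end{question}

\begin{remark}
Our method and that of~\cite{DKLT} are complementary. The Conway knot has determinant one, so it is invisible here. On the other hand, the monotone invariants used in~\cite{DKLT} give no information on knots that can be unknotted by null-homologous twists of either one of the two signs. Theorem~\ref{thm:relations} applies to many such knots; see Section~\ref{sec:examples}.
\end{remark}

\subsection*{Organisation}
Section~\ref{sec:cancel} treats the cancellation of correction terms, and Section~\ref{sec:lattices} the lattice theory. The results above are proved in Section~\ref{sec:alternating}. Section~\ref{sec:examples} contains examples.

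\section{Correction terms, cancellation, and infinite order}\label{sec:cancel}

All manifolds are smooth, compact and oriented. We first set up a Witt group of linking forms decorated by a function, in the spirit of Gilmer's treatment of Casson--Gordon invariants~\cite{Gil83}.

\begin{definition}
A \emph{$d$-form} is a pair $A=(G,f)$, where $G$ is a finite abelian group of odd order and $f\colon G\to\Q$ is a function with $f(0)=0$, such that
\[
b(x,y)=f(x+y)-f(x)-f(y)\in\Q/\Z
\]
is a non-degenerate bilinear pairing.
\end{definition}

We set $-A=(G,-f)$ and $(G,f)\oplus(G',f')=(G\oplus G',f+f')$. A non-zero $d$-form is \emph{indecomposable} if it is not a direct sum of two non-zero $d$-forms. Non-degeneracy has the following consequence:
\begin{equation}\label{eq:noperiod}
\text{if } f(x+g)=f(x)\text{ for all }x\in G,\text{ then } g=0 .
\end{equation}

A subgroup $H\subset G$ is \emph{null} if $H\subset H^\perp$ and $f$ is constant on each coset of $H$ in~$H^\perp$. In that case $A_H=(H^\perp/H,f)$ is again a $d$-form, which we call a \emph{reduction} of~$A$. A reduction of a reduction is a reduction. We say that $A$ is \emph{minimal} if it has no non-zero null subgroup; direct summands of a minimal $d$-form are minimal. A \emph{metaboliser} is a null subgroup $N$ with $N=N^\perp$, or equivalently a subgroup of order $\sqrt{|G|}$ on which $f$ vanishes. If there is one, $A$ is \emph{metabolic}.

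\begin{lemma}\label{lem:witt}
Let $A=(G,f)$ and $A'=(G',f')$ be $d$-forms.
\begin{enumerate}[label=(\alph*)]
\item If $N$ is a metaboliser of $A\oplus A'$, then $H=N\cap G$ and $H'=N\cap G'$ are null, the projections of $N$ are $H^\perp$ and $H'^\perp$, and $A_H\cong -A'_{H'}$.
\item If $H$ is null in $A$, then $A$ is metabolic if and only if $A_H$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The orthogonal complement of $\pr_G(N)$ in $G$ is $N^\perp\cap G=H$. Hence $H^\perp=\pr_G(N)\supset H$. If $(x,y)\in N$ and $h\in H$, then $f(x+h)=-f'(y)=f(x)$, so $H$ is null. The same holds for~$H'$, and $N/(H\oplus H')$ is the graph of the required isomorphism.

(b) The preimage of a metaboliser of $A_H$ is a metaboliser of~$A$. Conversely, let $N$ be a metaboliser of $A$, and put $N'=(N\cap H^\perp)+H$. Then $f$ vanishes on~$N'$, and $N'^\perp=(N+H)\cap H^\perp=N'$. So $N'/H$ is a metaboliser of~$A_H$.
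\end{proof}

Let $A_0$ and $A_0'$ be minimal reductions of $A$ and~$A'$. By Lemma~\ref{lem:witt}, $A\oplus -A'$ is metabolic if and only if $A_0\cong A_0'$. Taking $A'=A$, we see that the minimal reduction of $A$ is unique up to isomorphism. We call it the \emph{core} of~$A$. Identifying $d$-forms with isomorphic cores, we obtain an abelian group $\WW$ under direct sum, in which $[A]=0$ exactly when $A$ is metabolic.

The next proposition is the key to sums with many terms. Its use of characters is similar to the proof of the MacWilliams equivalence theorem in~\cite{WW96}.

\begin{prop}\label{prop:pairing}
Let $A_1,\dots,A_n$ be minimal indecomposable $d$-forms. If $A_1\oplus\dots\oplus A_n$ is metabolic, then the indices can be split into pairs $\{i,j\}$ with $A_j\cong -A_i$.
\end{prop}

\begin{proof}
Write $A_i=(G_i,f_i)$, and let $N$ be a metaboliser of the sum. By Lemma~\ref{lem:witt}(a) and minimality, each projection $\pr_i\colon N\to G_i$ is onto. We may therefore regard the character group $X_i$ of $G_i$ as a subgroup of the character group $X$ of~$N$. We write these groups additively. Since $N$ is a subgroup of $\bigoplus G_i$ of square-root order,
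\begin{equation}\label{eq:count}
X=X_1+\dots+X_n\qquad\text{and}\qquad |X|^2=|X_1|\cdots|X_n| .
\end{equation}

For $s\in X$, let $c_i(s)$ be the Fourier coefficient of $f_i\circ\pr_i$ at~$s$. Put
\[
S_i=\{s\in X\setminus\{0\} : c_i(s)\neq 0\}\subset X_i .
\]
By \eqref{eq:noperiod}, no non-zero element of $G_i$ is annihilated by all of~$S_i$. Hence $S_i$ generates~$X_i$. Since $\sum_i f_i\circ \pr_i=0$, we have $\sum_i c_i(s)=0$ for all~$s$. So each element of $S_i$ lies in $S_j$ for some $j\neq i$. For an unordered pair $p=\{i,j\}$, let $X_p=X_{ij}$ be the subgroup generated by $S_i\cap S_j$. Then
\[
X_i=\sum_{j\neq i}X_{ij}\qquad\text{and}\qquad X=\sum_p X_p .
\]

List the pairs in any order $p_1,p_2,\dots$. Let $V_k$ be the sum of the $X_{p_l}$ with $l\le k$, and let $V_k^i\subset V_k$ be the sum of those with $i\in p_l$; here $V_0=V_0^i=0$. For each of the two indices $i\in p_k$, we have
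\begin{equation}\label{eq:index}
[V_k:V_{k-1}]=[X_{p_k}:X_{p_k}\cap V_{k-1}]\le[X_{p_k}:X_{p_k}\cap V^i_{k-1}]=[V^i_k:V^i_{k-1}] .
\end{equation}
Multiplying all these inequalities gives $|X|^2\le|X_1|\cdots|X_n|$. By \eqref{eq:count}, each of them is an equality, whichever order was chosen.

Now fix $i$, and choose an order that begins with the pairs containing~$i$. When $p_k=\{i,j\}$ is reached, we have $V^j_{k-1}=0$. Equality in \eqref{eq:index} for the index $j$ gives $[V_k:V_{k-1}]=|X_{ij}|$. Hence $X_i$ is the \emph{direct} sum of the groups~$X_{ij}$. In the dual decomposition $G_i=\bigoplus_j G_{ij}$, each character in $S_i$ depends on one coordinate only. As $f_i(0)=0$, it follows that $f_i(\sum_j x_j)=\sum_j f_i(x_j)$ for $x_j\in G_{ij}$. This is a direct sum decomposition of~$A_i$. Since $A_i$ is indecomposable, there is exactly one $j\neq i$ with $S_i\cap S_j\neq\emptyset$.

This splits the indices into pairs. For such a pair $\{i,j\}$ we have $X_i=X_{ij}=X_j$, and $c_i(s)=-c_j(s)$ for all $s\ne0$. So $\pr_i$ and $\pr_j$ have the same kernel, and $f_i\circ\pr_i+f_j\circ\pr_j$ is constant, hence zero. Therefore $A_j\cong-A_i$.
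\end{proof}

\begin{corollary}\label{cor:W}
Choose one representative $A$ of each unordered pair $\{A,-A\}$ of isomorphism classes of minimal indecomposable $d$-forms. Then $\WW$ is the direct sum of the cyclic groups generated by the classes~$[A]$. The order of $[A]$ is two if $A\cong -A$, and infinite otherwise.
\end{corollary}

\begin{proof}
These classes generate $\WW$, because every core is a sum of minimal indecomposable $d$-forms. Suppose that $\sum n_A[A]=0$. Apply Proposition~\ref{prop:pairing} to the sum containing $|n_A|$ copies of $A$ or of~$-A$, according to the sign of~$n_A$. It shows that $n_A$ is even if $A\cong-A$, and zero otherwise.
\end{proof}

We now bring in topology. The correction term $d(Y,\mathfrak s)\in\Q$ of a spin$^c$ rational homology sphere has the following properties~\cite[Theorem~1.2]{OS03}. It is additive under connected sum and changes sign with the orientation. It vanishes if $\mathfrak s$ extends over a rational homology ball bounded by~$Y$. Finally, if $(Y,\mathfrak s)=\partial(W,\mathfrak t)$, then
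\begin{equation}\label{eq:mod2}
d(Y,\mathfrak s)\equiv \tfrac14\bigl(c_1(\mathfrak t)^2-\sigma(W)\bigr)\pmod{2\Z}.
\end{equation}
Suppose that $G=H^2(Y;\Z)$ has odd order. Then $c_1$ is a bijection from the spin$^c$ structures to~$G$, so that $d$ is a function on~$G$. We set $A(Y)=(G,d-d(0))$ and $A(K)=A(\Sigma(K))$.

\begin{lemma}\label{lem:hom}
The pair $A(Y)$ is a $d$-form, and $2b$ is the linking form up to sign. If $Y$ bounds a rational homology ball, then $A(Y)$ is metabolic. Consequently, $K\mapsto[A(K)]$ defines a homomorphism $\CC\to\WW$.
\end{lemma}

\begin{proof}
Choose a simply connected $W$ with boundary $Y$, and let $L=H_2(W)$ with its intersection form, so that $G=L^*/L$. Choose a characteristic element $\chi_0\in L$. For $\xi\in L^*$, applying \eqref{eq:mod2} to $\chi_0+2\xi$ and to $\chi_0$ gives
\begin{equation}\label{eq:quadratic}
d([2\xi])-d(0)\equiv \chi_0\cdot\xi+\xi\cdot\xi\equiv\xi\cdot\xi\pmod \Z .
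\end{equation}
Since multiplication by two is invertible on~$G$, this proves the first claim.

Let $Y$ bound a rational homology ball~$B$. The image $N$ of $H^2(B)$ in $G$ has order~$\sqrt{|G|}$; see~\cite{CG86}. Exactly $|N|$ spin$^c$ structures on $Y$ extend over~$B$, and their Chern classes lie in~$N$. So $d$ vanishes on~$N$, which is thus a metaboliser. The last claim follows because the double cover of $B^4$ branched along a slice disk is a rational homology ball.
\end{proof}

In particular, $K$ is minimal in the sense of Definition~\ref{def:minimal} if and only if $A(K)$ is minimal.

\section{Regular lattices}\label{sec:lattices}

From now on, lattices are integral and positive definite, and we write $|v|^2=v\cdot v$. A vector $\chi\in L^*$ is \emph{characteristic} if $\chi\cdot v\equiv|v|^2\pmod 2$ for all $v\in L$. These vectors form a coset $\Char(L)$ of~$2L^*$. If $G_L=L^*/L$ has odd order, then $\chi\mapsto[\chi]$ induces a bijection $\Char(L)/2L\to G_L$, and we define
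\[
d_L(x)=\min\bigl\{\tfrac14(|\chi|^2-\rk L) : \chi\in\Char(L),\ [\chi]=x\bigr\}.
\]
All the numbers over which the minimum is taken are congruent modulo~$2\Z$. The computation \eqref{eq:quadratic} shows that $A(L)=(G_L,d_L-d_L(0))$ is a $d$-form, with $2b([\xi],[\eta])=\xi\cdot\eta$ modulo~$\Z$. Note that $d_{\Z}=0$, and that
\begin{equation}\label{eq:over}
\Char(\overline L)=\Char(L)\cap\overline L^{\,*}\quad\text{whenever $L\subset\overline L$ has odd index.}
\end{equation}

Let $E$ be a finite set, identified with the standard basis of $\Z^E$, and let $L\subset\Z^E$ be a primitive sublattice. The orthogonal projections $\pi$ and $\pi'$ map $\Z^E$ onto $L^*$ and $(L^\perp)^*$. They induce isomorphisms
\begin{equation}\label{eq:glue}
G_L\cong\Z^E/(L\oplus L^\perp)\cong G_{L^\perp}.
\end{equation}
A \emph{circuit} of $L$ is a non-zero vector of $L$ with coprime entries and inclusion-minimal support. The supports of the circuits define a matroid $M(L)$ on~$E$, and $M(L^\perp)$ is the dual matroid~$M(L)^*$. The \emph{loops} are the elements of $E$ that lie in~$L$, and the \emph{coloops} are those that lie in~$L^\perp$. Deleting loops and coloops does not change~$A(L)$. The matroid is \emph{connected} if there is no partition $E=E_1\sqcup E_2$ into non-empty sets with $L=(L\cap\Z^{E_1})\oplus(L\cap\Z^{E_2})$.

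The sublattice $L$ is \emph{regular} if all entries of its circuits lie in $\{0,\pm1\}$. Then $L^\perp$ is regular too~\cite{Tut65}. The basic example is the lattice of integer flows on a graph, whose matroid is the cycle matroid. We will use the theorem of Su--Wagner~\cite{SW10} that two regular lattices without coloops are isometric if and only if their matroids are isomorphic.

The `only if' part of the following lemma is known; see~\cite{Gre13} for graphs and~\cite{Gio08,BBY19} in general. The converse is what allows us to deal with knots that are not minimal.

\begin{lemma}\label{lem:regular}
A primitive sublattice $L\subset\Z^E$ is regular if and only if every coset of $L\oplus L^\perp$ in $\Z^E$ meets $\{0,1\}^E$.
\end{lemma}

The substitution $\chi=2x-(1,\dots,1)$ shows that the condition can also be put as follows: every coset of $2(L\oplus L^\perp)$ in $\Char(\Z^E)$ meets $\{\pm1\}^E$.

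\begin{proof}
Suppose that $L$ is regular, and let $\chi\in\Char(\Z^E)$ have least norm in its coset. Assume that $|\chi_e|\ge3$ for some~$e$. By the Farkas lemma for circuits~\cite{Roc69}, there is a circuit $v$ of $L$ or of $L^\perp$ with $v_e\neq0$ and $\chi_iv_i\ge0$ for all~$i$. Its entries lie in $\{0,\pm1\}$, so $\chi\cdot v>|v|^2$. Thus $|\chi-2v|^2<|\chi|^2$, a contradiction.

Conversely, suppose that $L$ has a circuit $c$ with $|c_j|\ge2$ for some~$j$. Let $B$ be the support of $c$ with $j$ removed. Since the entries of $c$ are coprime, there is $k\in B$ with $c_k/c_j\notin\Z$. Put $a=c/c_j$. No non-zero vector of $L$ is supported in~$B$, so the projection $L^\perp\otimes\Q\to\Q^B$ is onto. Choose $a'\in L^\perp\otimes\Q$ whose restriction to $B$ is the $k$-th basis vector. Then
\begin{equation}\label{eq:aa}
a_e\in\Z\ \text{ for }e\notin B,\qquad a'_e\in\Z\ \text{ for }e\in B,\qquad \sum_{e\in B}a_ea'_e\notin\Z .
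\end{equation}
These properties persist if we subtract a vector $v\in L$ from~$a$. They also persist if we subtract $v'\in L^\perp$ from~$a'$, because $\sum_{e\in B}a_ev'_e=-\sum_{e\notin B}a_ev'_e\in\Z$.

Let $x\in\Z^E$ have entries $\lceil a_e+a'_e\rceil$, and assume that $x-v-v'\in\{0,1\}^E$ for some $v\in L$ and $v'\in L^\perp$. After replacing $a,a'$ by $a-v,a'-v'$, we have $-1<a_e+a'_e\le1$ for all~$e$. One of the two numbers $a_e,a'_e$ is an integer, and so this forces $a_ea'_e\le0$. But $\sum_e a_ea'_e=0$, since $a$ and $a'$ are orthogonal. Hence all the products vanish, contradicting \eqref{eq:aa}. So the coset of $x$ does not meet $\{0,1\}^E$.
\end{proof}

For the rest of this section, all lattices have odd determinant. If $L$ is regular, then, under the identification \eqref{eq:glue},
\begin{equation}\label{eq:dual}
d_{L^\perp}=-d_L .
\end{equation}
Indeed, by \eqref{eq:over}, the least norm in the coset of $2(L\oplus L^\perp)$ in $\Char(\Z^E)$ that corresponds to $x\in G_L$ is $|E|+4d_L(x)+4d_{L^\perp}(x)$. By Lemma~\ref{lem:regular}, it equals~$|E|$.

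The following gluing argument is adapted from Greene~\cite{Gre13}. It relies on Elkies's theorem~\cite{Elk95}: a unimodular lattice of rank $n$ has a characteristic vector of norm at most~$n$, and one of norm less than $n$ unless it is isometric to~$\Z^n$.

\begin{lemma}\label{lem:gluing}
Let $L_1,L_2$ be lattices with $A(L_2)\cong-A(L_1)$, and put $\delta=d_{L_1}(0)+d_{L_2}(0)$. Then $\delta\le0$. If $\delta=0$, then $L_1$ embeds in $\Z^{\rk L_1+\rk L_2}$ as a regular sublattice with orthogonal complement isometric to~$L_2$.
\end{lemma}

\begin{proof}
Let $\varphi\colon G_{L_1}\to G_{L_2}$ be the given isomorphism, and let
\[
U=\{(\xi,\eta)\in L_1^*\oplus L_2^* : \varphi[\xi]=[\eta]\}.
\]
Since $\varphi$ negates the pairings, $U$ is a unimodular lattice, in which $L_1$ and $L_2$ are each other's orthogonal complements. By \eqref{eq:over}, the least norm in every coset of $2(L_1\oplus L_2)$ in $\Char(U)$ is $\rk U+4\delta$. Elkies's theorem gives $\delta\le0$. If $\delta=0$, it gives $U\cong\Z^{\rk U}$, and then every coset contains a vector with entries~$\pm1$. Now apply Lemma~\ref{lem:regular}.
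\end{proof}

We need three facts about the $d$-forms of regular lattices: they determine the matroid, they decompose only when the matroid does, and their reductions again come from regular lattices. For graphs, the first of these is due to Greene~\cite{Gre13}.

\begin{prop}\label{prop:determine}
Let $L_1$ and $L_2$ be regular lattices without loops or coloops. Then $A(L_1)\cong A(L_2)$ if and only if $M(L_1)\cong M(L_2)$.
\end{prop}

\begin{proof}
The `if' direction follows from the Su--Wagner theorem. For the converse, apply Lemma~\ref{lem:gluing} to the pairs $(L_1,L_2^\perp)$ and $(L_2,L_1^\perp)$. By \eqref{eq:dual}, the two values of $\delta$ are opposite, so both are zero. We obtain a regular embedding of $L_1$ with complement isometric to $L_2^\perp$; let $M$ be its matroid. Neither $L_1$ nor $L_2^\perp$ contains a vector of norm one, so $M$ has no loops or coloops. The Su--Wagner theorem gives $M\cong M(L_1)$ and $M^*\cong M(L_2^\perp)=M(L_2)^*$.
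\end{proof}

\begin{prop}\label{prop:indecomposable}
Let $L\subset\Z^E$ be a regular lattice without loops or coloops, with $E\ne\emptyset$. Then $A(L)\neq0$. If $M(L)$ is connected, then $A(L)$ is indecomposable.
\end{prop}

\begin{proof}
Write $A(L)=(G,f)$ and $g_e=[\pi e]$ for $e\in E$. The elements $g_e$ generate~$G$. They are non-zero, because $0<|\pi e|^2<1$.

For $g\in G$, consider the second difference
\[
D_g(x)=f(x+2g)-2f(x)+f(x-2g),
\]
and let $w(g)=\max D_g-\min D_g$. Let $\xi\in L^*$ represent~$g$, and let $\chi$ attain the minimum that defines~$d_L(x)$. Comparing $\chi$ with $\chi\pm2\xi$ gives
\begin{equation}\label{eq:second}
D_g(x)\le2|\xi|^2\qquad\text{and}\qquad D_g(x)\equiv2|\xi|^2\pmod{2\Z}.
\end{equation}

We claim that $w(g)\ge2$ for $g\neq0$. Otherwise $D_g$ is constant by \eqref{eq:second}, and hence zero, since its values sum to zero. Then $f(x+2g)-f(x)$ is constant along each coset of $\langle g\rangle$. It sums to zero along that coset, so it vanishes, contradicting \eqref{eq:noperiod}.

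On the other hand, \eqref{eq:second} for $L$ and for $L^\perp$, together with \eqref{eq:dual}, gives $-2|\pi'e|^2\le D_{g_e}\le2|\pi e|^2$. Hence $w(g_e)\le2$.

Suppose now that $A(L)=(G_1,f_1)\oplus(G_2,f_2)$ with $G_1,G_2\neq0$. For $g_i\in G_i$, the function $D_{g_1+g_2}$ is the sum of $D_{g_1}$ and $D_{g_2}$, which depend on different coordinates. So $w(g_1+g_2)=w(g_1)+w(g_2)$. It follows that each $g_e$ lies in $G_1$ or in~$G_2$, which partitions $E$ into non-empty sets $E_1$ and~$E_2$. For $e\in E_1$ and $e'\in E_2$ we have $b(g_e,g_{e'})=0$, so $\pi e\cdot\pi e'$ is an integer. Its absolute value is less than one, so $\pi e\cdot e'=\pi e\cdot\pi e'=0$. Thus $\pi$ preserves the splitting $\R^{E_1}\oplus\R^{E_2}$, and $M(L)$ is not connected.
\end{proof}

\begin{prop}\label{prop:reduction}
Let $L\subset\Z^E$ be regular, let $H$ be a null subgroup of $A(L)$, and let $\overline L\subset L^*$ be the preimage of~$H$. Then $A(\overline L)=A(L)_H$ and $d_{\overline L}(0)=d_L(0)$, and $\overline L$ has a regular embedding in~$\Z^{|E|}$. If $H\neq0$, this embedding has a loop.
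\end{prop}

\begin{proof}
Since $H\subset H^\perp$, the lattice $\overline L$ is integral, and $G_{\overline L}=H^\perp/H$. For $x\in H^\perp$, \eqref{eq:over} gives
\[
d_{\overline L}(x+H)=\min_{h\in H}d_L(x+h)=d_L(x).
\]
This proves the first two claims. By \eqref{eq:dual}, $H$ is also null in $A(L^\perp)$. It determines an overlattice $L'$ of $L^\perp$ with $d_{L'}=-d_{\overline L}$. Lemma~\ref{lem:gluing}, applied to $\overline L$ and $L'$, provides the regular embedding.

Suppose that it has no loop. Then the orthogonal complement of $\overline L$ contains a vector $u$ without zero entries. Let $\chi\in\{\pm1\}^{|E|}$ be the vector of signs of~$u$, and let $\overline\chi\in\Char(\overline L)$ be its projection. For $v\in\overline L$, we have
\[
|\overline\chi-2v|^2-|\overline\chi|^2=4\sum_e(v_e^2-\chi_ev_e)\ge0 .
\]
Equality requires $v_e\in\{0,\chi_e\}$ for all $e$, and then $v\cdot u=0$ forces $v=0$. So $\overline\chi$ is the unique shortest vector of $\overline\chi+2\overline L$. However, this set is a union of $|H|$ cosets of~$2L$, and these all have the same least norm, because $H$ is null. Hence $H=0$.
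\end{proof}

\section{Alternating knots}\label{sec:alternating}

Let $K$ be an alternating knot with crossing number~$c(K)$. A reduced alternating diagram of $K$ has $c(K)$ crossings. Its two Tait graphs are planar duals without loops or bridges. Their flow lattices are the two Goeritz lattices of the diagram. They are complementary regular sublattices of $\Z^{c(K)}$, of determinant~$\det K$.

We use the following two results. First, Ozsv\'ath--Szab\'o~\cite{OS05} showed that the correction terms of $\Sigma(K)$ are given by the function $d_{\Lambda_K}$, where $\Lambda_K$ is the appropriate one of the two Goeritz lattices; see also~\cite{Gre13}. In particular, $A(K)\cong A(\Lambda_K)$. Passing to the mirror image exchanges the two lattices. Second, Greene~\cite{Gre13} showed that two alternating knots are mutants if and only if their double branched covers are diffeomorphic, and that this happens if and only if the covers have isomorphic correction terms. Together with Proposition~\ref{prop:determine} and the Su--Wagner theorem, this gives, for alternating knots $K$ and~$J$,
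\begin{equation}\label{eq:mutants}
A(K)\cong A(J)\quad\Longleftrightarrow\quad M(\Lambda_K)\cong M(\Lambda_J)\quad\Longleftrightarrow\quad\text{$K$ and $J$ are mutants.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:relations}]
Let $K$ be a prime alternating knot. Its Tait graphs have no cut vertex, since a cut vertex would exhibit $K$ as a connected sum of two knots of determinant greater than one. So $M(\Lambda_K)$ is connected, and $A(K)$ is indecomposable by Proposition~\ref{prop:indecomposable}.

(a) If $\Sigma(K_1\#\cdots\#K_n)$ bounds a rational homology ball, then $\bigoplus A(K_i)$ is metabolic by Lemma~\ref{lem:hom}. Proposition~\ref{prop:pairing} splits the indices into pairs with $A(K_j)\cong-A(K_i)=A(-K_i)$. By \eqref{eq:mutants}, $K_j$ is a mutant of~$-K_i$. Conversely, given such a pairing, the cover is a connected sum of manifolds of the form $Y\#-Y$, and so it bounds a rational homology ball.

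(b) By \eqref{eq:mutants}, the classes $[A(K)]$ for $K\in\mathcal K_\infty\cup\mathcal K_2$ generate distinct cyclic summands in Corollary~\ref{cor:W}. These summands are infinite for $K\in\mathcal K_\infty$, and of order two for $K\in\mathcal K_2$. Let $S\subset\WW$ be their sum. Since $K\#K$ is slice for $K\in\mathcal K_2$, the assignment $[A(K)]\mapsto K$ defines a homomorphism $S\to\CC$. It is a section of the composition of $\CC\to\WW$ with the projection onto~$S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
The $d$-form $A(K)$ is minimal, so it is its own core. By \eqref{eq:mutants}, it is not isomorphic to $-A(K)$. Hence $2[A(K)]\neq0$, and $[A(K)]$ has infinite order by Corollary~\ref{cor:W}. The statement for prime $K$ is the case $\mathcal K_\infty=\{K\}$, $\mathcal K_2=\emptyset$ of Theorem~\ref{thm:relations}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gordon}]
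A rigid knot that is a mutant of its mirror image is negative amphichiral. So Theorem~\ref{thm:relations}(b) applies to a set containing one knot from each pair $\{K,-K\}$ of rigid prime minimal alternating knots. The set $\mathcal K_\infty$ is infinite, since it accounts for the torus knots $T_{2,p}$ with $p$ an odd prime. So is~$\mathcal K_2$, since for each prime $p\equiv1\pmod4$ it contains the two-bridge knot of fraction $p/q$ with $q^2\equiv-1\pmod p$. Finally, a connected sum of negative amphichiral knots is negative amphichiral.
\end{proof}

We turn to alternating knots that need not be minimal.

\begin{theorem}[Refinement of Theorem~\ref{thm:all}]\label{thm:core}
Let $K$ be an alternating knot. The core of $A(K)$ is the $d$-form of a regular lattice without loops or coloops, whose matroid $M(K)$ is unique up to isomorphism. Moreover, the following hold.
\begin{enumerate}[label=(\alph*)]
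\item Concordant alternating knots have isomorphic matroids $M(K)$, and $M(-K)\cong M(K)^*$.
\item The matroid $M(K)$ has at most $c(K)$ elements. Equality holds if and only if $K$ is minimal, and then $M(K)\cong M(\Lambda_K)$.
\item We have $M(K)\cong M(K)^*$ if and only if $\Lambda_K\oplus\Lambda_K$ has a cubiquitous embedding in $\Z^{2r}$, where $r=\rk\Lambda_K$.
\item If $M(K)\not\cong M(K)^*$, then some homomorphism $\CC\to\Z$ does not vanish on~$K$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:reduction} to $\Lambda_K$ and a null subgroup whose reduction is the core, and then delete all loops and coloops. This gives the required lattice, and it proves~(b). Uniqueness follows from Proposition~\ref{prop:determine}. Part~(a) follows from Lemma~\ref{lem:hom} and~\eqref{eq:dual}.

By Proposition~\ref{prop:determine}, $M(K)\cong M(K)^*$ if and only if the core of $A(K)$ is isomorphic to its negative, that is, if and only if $2[A(K)]=0$. If this fails, then $[A(K)]$ has a non-zero coordinate in one of the infinite cyclic summands of Corollary~\ref{cor:W}. This proves~(d).

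For (c), put $L=\Lambda_K\oplus\Lambda_K$. We have to show that $A(L)$ is metabolic exactly when $L$ has a cubiquitous embedding. An embedding $L\subset\Z^{2r}$ has odd index and determines a subgroup $N=\Z^{2r}/L\subset G_L$ of order $\sqrt{|G_L|}$. It is cubiquitous if and only if every coset of $2L$ in $\Char(\Z^{2r})$ contains a vector with entries~$\pm1$. By \eqref{eq:over}, this means that $d_L$ vanishes on~$N$. So a cubiquitous embedding yields a metaboliser.

Conversely, let $N$ be a metaboliser of~$A(L)$. By Proposition~\ref{prop:reduction}, the overlattice $\overline L$ has determinant one and a regular embedding. By the first claim of Proposition~\ref{prop:indecomposable}, this embedding has only loops and coloops, so $\overline L\cong\Z^{2r}$. Therefore $d_L(0)=d_{\overline L}(0)=0$, and $d_L$ vanishes on~$N$.
\end{proof}

Theorem~\ref{thm:all} follows from (c) and (d), applied to $K$ or to~$-K$. Parts (a) and (b), together with \eqref{eq:mutants}, also show the following. If an alternating knot $J$ is concordant to a minimal alternating knot~$K$, then $c(J)\ge c(K)$, with equality only if $J$ is a mutant of~$K$.

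\section{Examples}\label{sec:examples}

The matroid $M(K)$ can be computed from a Tait graph by a finite search. One tabulates $d_{\Lambda_K}$ using the vectors with entries $\pm1$, and then looks for null subgroups. Often no search is needed, as the following criterion shows. Recall that an alternating knot is \emph{special} if one of its Tait graphs is bipartite.

\begin{prop}\label{prop:special}
An alternating knot $K$ is minimal if it is special, or if the dual of one of its Goeritz lattices contains no vector of norm one.
\end{prop}

\begin{proof}
Suppose that $K$ is not minimal. By Proposition~\ref{prop:reduction} and \eqref{eq:dual}, each of the two Goeritz lattices $\Lambda$ has an overlattice of odd index, inside $\Lambda^*$, that contains a vector of norm one. An odd multiple of this vector lies in $\Lambda$ and has odd norm. But the flow lattice of a bipartite graph is even.
\end{proof}

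A self-dual matroid has twice as many elements as its rank. Hence a minimal alternating knot of finite order has two Tait graphs with the same number of vertices, and in particular it has even crossing number. This is a concordance analogue of Tait's conjecture on the crossing numbers of amphichiral alternating knots.

Consider the twist knot with $2n+2$ crossings and determinant $4n+1$. Its Tait graphs have $3$ and $2n+1$ vertices. Theorem~\ref{thm:relations}(b) shows that these knots, for $n\ge2$ with $4n+1$ square-free, form a basis of a free direct summand of~$\CC$. Their linear independence follows from~\cite{Lis07}; the new point is that they split off. Each of them can be unknotted by changing only positive crossings, and also by changing only negative crossings. So every invariant that is monotone in the sense of~\cite{DKLT} takes the same value on them as on the unknot, even after applying a satellite operation.

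Next, consider the pretzel knots $P(a_1,\dots,a_m)$ with $m\ge3$, all $a_i\ge2$, and square-free determinant. One Tait graph consists of $m$ paths, of lengths~$a_i$, joining two vertices. Its matroid determines the multiset $\{a_1,\dots,a_m\}$, and its flow lattice has rank $m-1$, which is less than half the number of edges. So choosing one knot for each multiset again gives a basis of a free direct summand of~$\CC$.

Knots that are not minimal include the slice knot $6_1$, for which $M(6_1)$ is empty, and the knot $8_{11}$, which is concordant to a trefoil~\cite{Liv04} and hence has a three-element matroid. In both cases, $M(K)$ is again the matroid of an alternating knot. We do not know whether this is always so.

\begin{question}
Is $M(K)$ the cycle matroid of a planar graph for every alternating knot~$K$?
\end{question}

\end{document}
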